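# The Hilbert–Smith conjecture for cohomology manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** THEOREM. *A locally compact group that acts effectively on a connected integral cohomology manifold is a Lie group.*

The space need not be metrizable, locally contractible, or of finite covering dimension. We also show that the $p$-adic integers can raise the dimension of a compactum by three, so Yang's bound of 1960 is sharp.

## Introduction

The Hilbert–Smith conjecture [S] asserts that a locally compact group acting effectively on a connected manifold is a Lie group. Its essential case concerns the group $A_p$ of $p$-adic integers. The classical work on it was done for cohomology manifolds, the generalized manifolds of Wilder and Borel. Yang [Y] (cf. [BRW]) proved that an effective action on a cohomology $n$-manifold $X$ would have $\dim_{\mathbb Z}X/A_p=n+2$. He also proved that $\dim_{\mathbb Z}X/A_p\le\dim_{\mathbb Z}X+3$ for every locally compact $X$.

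This left two questions: whether the actions in the first theorem exist, and whether the bound in the second is attained. Raymond and Williams [RW] realized a jump of two. Levin [Le] characterized the resulting orbit spaces and found a restriction on any jump of three. Dranishnikov and West [DW] showed that the covering dimension of the orbit space obeys no bound for the group $\prod_{i=1}^\infty\mathbb Z/p$.

For topological manifolds the conjecture was proved for Lipschitz actions in [RS], in dimension three by Pardon [P], and in all dimensions in the recent preprint [O]. The last proof works in a coordinate chart, with sheaves generated by direct images from finite polyhedra. A cohomology manifold need not have charts. It need not be a cell-like image of a manifold [BFMW], and it may have infinite covering dimension [D]. The earlier results for such spaces known to us have additional hypotheses, such as the metric ones in [M].

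We answer both questions. Actions are jointly continuous, and a Lie group may have any number of components.

**Theorem A.** *A locally compact group acting effectively on a connected cohomology manifold over $\mathbb Z$ is a Lie group.*

In particular, isometry groups of finite-dimensional Busemann $G$-spaces are Lie groups, as are automorphism groups of finite-dimensional compact connected projective planes and generalized polygons (Corollary A).

**Theorem B.** *For every prime $p$ and every $n\ge3$, the group $A_p$ acts on an $n$-dimensional compact metric space $X$ with $\dim X/A_p=\dim_{\mathbb Z}X/A_p=n+3$.*

Theorem A comes from computing a signature in two ways. A *target* is a simply connected pointed compact polyhedron $T$ together with an open subset $B\times\mathbb R$ missing the base point, where $B$ is a compact polyhedron carrying a flat Hermitian bundle $E$. Write $X^+$ for the one-point compactification of $X$. When $X$ is an oriented cohomology manifold of dimension $4l+1$, we attach an integer $\operatorname{sig}(g)$ to each pointed map $g:X^+\to T$. It plays the role of the signature of $g^{-1}(B\times0)$ with coefficients in $E$.

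**Theorem C.** *Let $Y$ be a connected oriented cohomology $n$-manifold, $n\equiv3\pmod4$. Let $U\subset Y$ be a nonempty connected open set such that $H^i_c(U;\mathbb Q)\to H^i_c(Y;\mathbb Q)$ is zero for $i\ne n$.*

1. *If an infinite profinite group acts effectively on $Y$ preserving orientation, then $\operatorname{sig}(g)=0$ for every target $T$ and every $g:(U\times\mathbb R^2)^+\to T$.*
2. *There are a target $T$ and a map $g:(U\times\mathbb R^2)^+\to T$ with $\operatorname{sig}(g)\neq0$.*

Part (1) takes its central idea from [O]: concentrate an invariant map over a region where a finite quotient of the group acts freely, and multiply by a locally constant eigenfunction. We replace the Witt groups of sheaves used there by an equivariant form of Novikov's signature of a hypersurface [N], twisted as in Gromov's proof of Novikov's theorem [G]. For topological manifolds part (2) is immediate, so we obtain a short proof of the theorem of [O], which we do not assume.

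The main new difficulty is part (2). Its model is Quinn's theorem [Q] that the local index of an ENR homology manifold is $1$ modulo $8$. We prove a congruence modulo $2$ for all cohomology manifolds. This step uses integer coefficients, and we make no claim for cohomology manifolds over a field.

Theorem B is independent of the rest and is proved in the last section.

## Preliminaries

Apart from infinite CW complexes, spaces are locally compact and Hausdorff. Cohomology is sheaf cohomology, and tensor products of complexes are derived. Throughout, $m=2k$ is a positive multiple of $4$.

**Definition.** A space $X$ is a *cohomology $n$-manifold* if $\dim_{\mathbb Z}X<\infty$, $X$ is cohomologically locally connected over $\mathbb Z$, and its integral Borel–Moore local homology at each point is that of $\mathbb R^n$.

**Theorem 1 (Wilder, Borel; see [Bo, Ch. I], [Br, II.17, V.16]).** *Let $X$ be a cohomology $n$-manifold.*

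1. *$X$ is locally connected and locally orientable, and $\dim_{\mathbb Z}X=n$. Open subsets of $X$, and $X\times\mathbb R$, are cohomology manifolds.*
2. *An orientation gives a map $\int_X:H^n_c(X;\mathbb Z)\to\mathbb Z$, compatible with extension from open subsets. It is an isomorphism if $X$ is connected.*
3. *Each point has a connected open neighborhood $U$ for which $H^i_c(U;\mathbb Z)\to H^i_c(X;\mathbb Z)$ is zero when $i\ne n$.*
4. *If $K,K'$ are compact and $K\subset\operatorname{int}K'$, then $H^*(K';\mathbb Z)\to H^*(K;\mathbb Z)$ has finitely generated image.*
5. *If $X$ is oriented and $\mathcal L$ is a local system of finitely generated free modules over a ring $\Lambda$, then cup product and $\int_X$ give*
$$R\Gamma(X;\mathcal L^*)\cong R\operatorname{Hom}_\Lambda(R\Gamma_c(X;\mathcal L),\Lambda)[-n].$$

Part (5) is Verdier duality, the dualizing complex being $\Lambda[n]$ by (2) and (3).

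**Theorem 2 (Continuity and transfer [Br, II.14, II.19]).** *Let a profinite group $G$ act on $X$. For coefficients pulled back from $X/G$, every compactly supported cohomology class of $X$ has open stabilizer. Moreover, $H^*_c(X/G;\mathbb Q)=H_c^*(X;\mathbb Q)^G$.*

**Theorem 3 (Serre [Se]).**

1. *If $T$ is a simply connected compact polyhedron, there is an isomorphism, natural in the pointed compact space $Z$,*
$$[\Sigma^2Z,T]\otimes\mathbb Q\cong\bigoplus_i\tilde H^i(Z;\mathbb Q)\otimes\pi_{i+2}(T).$$
2. *If $P$ is a finite complex and $n$ is odd, every class in $H^n(P;\mathbb Z)$ has a nonzero multiple induced by a map $P\to S^n$.*

For finite complexes, (1) expresses that $\Omega T$ is rationally a product of Eilenberg–Mac Lane spaces. The general case follows by continuity.

**Theorem 4 (see [DS]).** *A locally compact group that is not a Lie group contains an infinite profinite subgroup.*

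A *flat Hermitian bundle* $E$ is a local system of finite-dimensional complex vector spaces with a parallel nondegenerate Hermitian form. As a vector bundle it splits into a positive part $E^+$ and a negative part $E^-$. Put $\kappa(E)=\sum_j2^j\operatorname{ch}_j(E^+-E^-)$.

**Theorem 5 (Atiyah [A], Lusztig [Lu]).** *On a closed oriented smooth $4l$-manifold $N$, the intersection form on $H^{2l}(N;E)$ has signature $\pm\langle\kappa(E)L(N),[N]\rangle$, where $L$ is Hirzebruch's class.*

**Example (Gromov [G]).** Uniformization gives a flat $SU(1,1)$-bundle on a surface of genus two for which $E^+-E^-$ has rank zero and nonzero degree. Let $B_0$ be the product of $k$ such surfaces, and let $E_0$ be the external tensor product of the bundles. Then $\kappa(E_0)$ is a nonzero element of $H^m(B_0;\mathbb Q)$. The product of the surface with $\mathbb R$ embeds in $\mathbb R^3$, so by induction $B_0\times\mathbb R$ embeds smoothly as an open subset of $\mathbb R^{m+1}$.

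**Theorem 6 (Morgan–Sullivan [MS]).** *For a closed oriented smooth manifold $N$, the class $L_i(N)$ lifts to a class in $H^{4i}(N;\mathbb Z_{(2)})$ whose reduction modulo $2$ is the square of the Wu class $v_{2i}(N)$.*

**Theorem 7 (Leary's metric Kan–Thurston theorem [L]).** *Every finite connected complex receives a map from a finite connected locally CAT(0) cube complex that is an isomorphism on integral homology.*

We next recall Ranicki's symmetric complexes [R1], [R2]. Let $B$ be a finite connected aspherical complex, $\pi=\pi_1B$ and $\Lambda=\mathbb Z\pi$. A complex of modules is *perfect* if it is quasi-isomorphic to a bounded complex of finitely generated projectives.

**Definition.** An *$r$-dimensional symmetric complex* is a cochain complex $C$ of right $\Lambda$-modules with a sesquilinear pairing $C\otimes_{\mathbb Z}C\to\Lambda[-r]$ that is symmetric up to coherent homotopy. It is *Poincaré* if it is perfect and the adjoint
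$$C\to C^\vee=R\operatorname{Hom}_\Lambda(C,\Lambda)[-r]$$
is an isomorphism. A *Lagrangian* is a map $C'\to C$ from a perfect complex, with a nullhomotopy of the induced structure that makes $C'\to C\to C'^\vee$ exact. Poincaré complexes modulo those with a Lagrangian form the group $L^r(\Lambda)$. We allow cochains in all degrees, so $C\mapsto C[-2]$ identifies $L^r(\Lambda)$ with $L^{r+4}(\Lambda)$.

Write $H^i(C;V)=H^i(C\otimes_\Lambda V)$. As a $\pi\times\pi$-module, $\Lambda$ is induced from the diagonal. Hence an invariant pairing $V\otimes V'\to\Bbbk$ into an abelian group gives products
$$H^i(C;V)\times H^j(C;V')\to H_{r-i-j}(B;\Bbbk),\qquad(x,y)\mapsto x\cdot y.$$
For a Poincaré complex with $4\mid r$ and a flat Hermitian bundle $E$ on $B$, the product on $H^{r/2}(C;E)$ is a nondegenerate Hermitian form. We denote its signature by $\operatorname{sign}(C;E)$.

The higher symmetry homotopies $\varphi_s$ define natural linear maps
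$$q_j:H^{r-j}(C;\mathbb Z/2)\to\mathbb Z/2,\qquad q_j(x)=\varphi_{r-2j}(x,x).$$
If $C$ is Poincaré, its *Wu class* $v_j(C)\in H^j(C;\mathbb Z/2)$ is defined by $v_j(C)\cdot x=q_j(x)$.

Here is the basic example. Let $\beta:K\to B$ be a map, and let $\mathcal L$ be the local system of free rank one $\Lambda$-modules induced from the universal cover of $B$. Cup product and any morphism $\int:R\Gamma_c(K;\mathbb Z)\to\mathbb Z[-r]$ make $R\Gamma_c(K;\mathcal L)$ a symmetric complex. Its cohomology with coefficients in $V$ is $H_c^*(K;\beta^*V)$, and
$$q_j(x)=\int Sq^jx,\qquad\langle c,x\cdot y\rangle=\pm\int\beta^*c\cup x\cup y\quad\text{for }c\in H^*(B;\mathbb Z).\tag{$*$}$$
The second formula is naturality of the product for the morphism $V\to V[\deg c]$ defined by $c$. A closed oriented manifold mapping to $B$ gives a Poincaré complex in this way.

**Proposition 8 (Ranicki's boundary construction [R1]).** *Let $D$ be a perfect $(r+1)$-dimensional symmetric complex, and form the exact triangle*
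$$D\to D^\vee\xrightarrow{\rho}\partial D\xrightarrow{\delta}D[1].$$
*Then $\partial D$ is an $r$-dimensional Poincaré complex with Lagrangian $\rho$. The pairing of $\rho y$ with $x$ is, up to sign, the evaluation of $y$ on $\delta x$. Moreover, $q_j(x)=q_j(\delta x)$.*

The last identity is the invariance of $q_j$ under algebraic suspension. The boundary construction exists in every stable $\infty$-category with duality and commutes with exact duality-preserving functors [CDH, §2.4].

**Theorem 9 (Bartels–Lück [BL], Weiss [We]).** *Let $B$ be a finite connected locally CAT(0) cube complex. Then $K_{-1}(\Lambda)=0$, and the assembly map $H_r(B;\mathbf L)\to L^r(\Lambda)$ is an isomorphism. Here $\mathbf L$ is the periodic symmetric $L$-spectrum of $\mathbb Z$, whose homotopy groups are $\mathbb Z,\mathbb Z/2,0,0$ in degrees $0,1,2,3$ modulo $4$.*

Indeed, [BL] gives the vanishing of $\tilde K_0(\Lambda)$ and of the negative $K$-groups, and the assembly isomorphism in quadratic $L$-theory. By [We], assembly is an isomorphism for the relative term between quadratic and visible symmetric $L$-theory. The visible and ordinary symmetric theories agree because $\pi$ has no element of order two. The five lemma gives the statement.

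## Lemmas

For a ring $\Lambda$, let $\mathcal Q$ be the Verdier quotient of its derived category by the perfect complexes. Call a morphism *negligible* if it is zero in $\mathcal Q$, that is, if it factors through a perfect complex.

**Lemma 10.** *Let $\mathcal L$ be a local system of finitely generated free $\Lambda$-modules on a cohomology manifold. Let $(K,J)$ and $(K',J')$ be compact pairs with $K\subset\operatorname{int}K'$ and $J\subset\operatorname{int}J'$. Then $R\Gamma(K',J';\mathcal L)\to R\Gamma(K,J;\mathcal L)$ is negligible.*

*Proof.* First let $J=J'=\emptyset$ and $\mathcal L=\mathbb Z$. By Theorem 1(4), the restriction is a composite $M_1\to M_2\to M_3$ of maps with finitely generated image in cohomology. Choose a perfect $P\to M_2$ whose image in cohomology contains that of $M_1$. Writing cones as quotients, we see that $M_1\to M_2/P$ is zero in cohomology. The map $M_2/P\to M_3/P$ still has finitely generated image in cohomology. It becomes zero in cohomology after another perfect complex is coned off in its target. In the derived category of $\mathbb Z$, a composite of two maps that are zero in cohomology is zero. Thus $M_1\to M_3$ is negligible. Tensoring with $\Lambda$ proves the absolute case whenever $\mathcal L$ is trivial on $K'$.

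We now use an elementary fact. Given two composable morphisms of exact triangles, if the first vanishes on the third terms and the second vanishes on the first terms, then the composite vanishes on the middle terms.

Suppose the absolute case holds inside each of two open sets $O_1,O_2$, and let $K'\subset O_1\cup O_2$. Write $K=K_1\cup K_2$ with $K_i\subset O_i$ compact. Enlarge each $K_i$ twice, each time to a compact neighborhood in $O_i\cap\operatorname{int}K'$. Applying the fact in $\mathcal Q$ to the three Mayer–Vietoris triangles proves the absolute case inside $O_1\cup O_2$. By compactness it holds in general.

For pairs, insert an intermediate pair and apply the fact to the triangles $R\Gamma(J)[-1]\to R\Gamma(K,J)\to R\Gamma(K)$. ∎

**Definition.** A *cut* consists of an oriented cohomology $(m+1)$-manifold $W$, a flat Hermitian bundle $E$ on $W$, and a closed cover $W=W_-\cup W_+$ with $K=W_-\cap W_+$ compact.

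Let $\delta:H^j(K)\to H^{j+1}_c(W)$ be the Mayer–Vietoris coboundary, and put $\int_K=\int_W\delta$. Since $k$ is even,
$$(x,y)=\int_Kx\cup\bar y$$
is a Hermitian form on $H^k(K;E)$, possibly degenerate. The image $P$ of $H^k(W;E)$ in this space is finite-dimensional by Lemma 10. Let $\operatorname{sig}(W)$ be the signature of $P$.

On classes from $W$, the form equals $\int_W\theta\cup x\cup\bar y$, where $\theta=\delta(1)\in H^1_c(W;\mathbb Z)$. Altering $W_\pm$ inside a compact set does not change $\theta$. It therefore does not change the form on $H^k(W;E)$.

Suppose a profinite group $G$ acts on $W$, preserving the orientation and $W_\pm$, and $E$ is pulled back from $W/G$. By Theorem 2, $G$ acts on $P$ through a finite quotient. Let $\operatorname{sig}_G(W)$ be the character of a maximal invariant positive subspace of $P$ minus that of a maximal invariant negative subspace. This is a **locally constant** function on $G$, with value $\operatorname{sig}(W)$ at $1$. Its restriction to a closed subgroup $H$ is $\operatorname{sig}_H(W)$.

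**Lemma 11.** *Let $P_\pm$ be the image of $H^k(W_\pm;E)$ in $H^k(K;E)$. Let $\Pi_\pm\supset P_\pm$ be invariant subspaces with $\Pi=\Pi_-\cap\Pi_+$ finite-dimensional. Then $\Pi$ has equivariant signature $\operatorname{sig}_G(W)$. In particular, $\operatorname{sig}_G(W')=\operatorname{sig}_G(W)$ for every invariant open neighborhood $W'$ of $K$.*

*Proof.* By Mayer–Vietoris, $P=P_-\cap P_+\subset\Pi$. Let $N_\pm\subset P_\pm$ be the image of $H^k_c(W_\pm;E)$. The form vanishes on each $N_\pm$, because $\delta$ kills classes that extend with compact support over one side.

For $x\in H^k(W;E)$ we have $(x|_K,y)=\pm\int_Wx\cup\delta\bar y$. Poincaré duality and the Mayer–Vietoris sequence with compact supports therefore give
$$P^\perp=\ker\delta=N_-+N_+.$$
Suppose $y=y_-+y_+\in\Pi$ with $y_\pm\in N_\pm$. Then $y_-\in\Pi_-$, and $y_-=y-y_+\in\Pi_+$. So both summands lie in $\Pi$. Thus $\Pi\cap P^\perp$ is the sum of two invariant totally isotropic subspaces. Its equivariant signature is zero, since $(y_-,y_+)\mapsto(y_-,-y_+)$ reverses the form on their direct sum.

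The signature of a finite-dimensional Hermitian space is the sum of the signatures of any subspace and of its orthogonal. Applying this to $P\subset\Pi$ in each isotypic component proves the first assertion. For the second, let $\Pi_\pm$ be the image of $H^k(W'\cap W_\pm;E)$. ∎

Now let $X$ be an oriented cohomology $(m+1)$-manifold with an orientation-preserving action of $G$. Let $g:X^+\to T$ be a $G$-invariant pointed map to a target. On $W=g^{-1}(B\times\mathbb R)$ it is a proper map $(\beta,\tau):W\to B\times\mathbb R$. The sets $W_\pm=\{\pm\tau\ge0\}$ and the bundle $\beta^*E$ form a cut. Define $\operatorname{sig}_G(g)=\operatorname{sig}_G(W)$, and omit $G$ when it is trivial.

**Lemma 12.** *The function $\operatorname{sig}_G(g)$ depends only on the pointed homotopy class of the induced map $X^+/G\to T$. If $X=Y\times\mathbb R^2$ with $G$ acting on $Y$, then $\operatorname{sig}_G$ is additive on the abelian group $[\Sigma^2(Y/G)^+,T]$.*

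*Proof.* Let $g_s$ be an invariant homotopy, with associated data $W_s,\beta_s,\tau_s$. Fix $t$, and put $W'=\tau_t^{-1}(-1,1)$ and $Z=\tau_t^{-1}[-1,1]$. The sets $Z$ and $X^+\setminus W'$ are compact. Hence, for $s$ near $t$,
$$Z\subset W_s,\qquad|\tau_s-\tau_t|<\tfrac12\text{ on }Z,\qquad\tau_s^{-1}(0)\subset W'.$$
By Lemma 11, the signatures of both $g_s$ and $g_t$ can be computed on $W'$. There the two closed covers agree outside the compact set $\tau_t^{-1}[-\frac12,\frac12]$. The two bundles are equivariantly isometric, because $\beta_s|_Z$ and $\beta_t|_Z$ are invariantly homotopic. So $\operatorname{sig}_G(g_s)$ is locally constant in $s$.

Concatenating two maps along a suspension coordinate produces the disjoint union of their cuts. This proves additivity. ∎

Lemmas 10–12 suffice for Theorem C(1). In the remainder of this section, $B$ is a finite connected locally CAT(0) cube complex and $\Lambda=\mathbb Z\pi_1B$. We fix $c\in H^m(B;\mathbb Z)$ and a flat Hermitian bundle $E$ on $B$ with
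$$\kappa(E)=\lambda c\ \text{ in }H^*(B;\mathbb Q),\qquad0\ne\lambda\in\mathbb Q.$$

**Lemma 13.** *For every $m$-dimensional Poincaré complex $C$ over $\Lambda$, the number $\lambda^{-1}\operatorname{sign}(C;E)$ lies in $\mathbb Z_{(2)}$, and*
$$\lambda^{-1}\operatorname{sign}(C;E)\equiv\langle c,v_0(C)\cdot v_0(C)\rangle\pmod2.$$

*Proof.* For a Poincaré complex $C$ of dimension $r=m+4i$, put
$$w(C)=v_{2i}(C)\cdot v_{2i}(C)\in H_m(B;\mathbb Z/2).$$
If $C'\to C$ is a Lagrangian, then $q_{2i}$ vanishes on the image of $H^*(C';\mathbb Z/2)$. This image is its own annihilator, so it contains $v_{2i}(C)$. All products vanish on $C'$, so $w(C)=0$. Thus $w$, like $\operatorname{sign}(\,\cdot\,;E)$, is a homomorphism on $L^r(\Lambda)$. Both are preserved by $C\mapsto C[-2]$. It is therefore enough to compare them when $r\ge\dim B+2$.

In this range, every element of $L^r(\Lambda)$ has an odd multiple represented by a smooth manifold. To see this, recall that $\Omega_r^{SO}(B)\to L^r(\Lambda)$ is induced by a map of spectra $MSO\to\mathbf L$, followed by assembly [R2, §16]. That map is onto on homotopy groups in degrees at least $2$. Generators are given by $\mathbb CP^{2j}$ and, for the de Rham invariant, by $\mathbb CP^{2j}\times SU(3)/SO(3)$.

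At the prime $2$, the spectrum $MSO$ is a wedge of suspensions of $H\mathbb Z_{(2)}$ and $H\mathbb Z/2$ [Wa]. Some subwedge therefore maps to $\mathbf L_{(2)}$ with a cofiber whose homotopy vanishes above degree $1$. It follows that $\Omega^{SO}_r(B)_{(2)}\to H_r(B;\mathbf L)_{(2)}$ is onto. Theorem 9 now proves the claim.

For a closed oriented smooth $r$-manifold $\beta:N\to B$, Theorem 5 and $(*)$ give
$$\lambda^{-1}\operatorname{sign}(N;E)=\pm\langle\beta^*c\cup L_i(N),[N]\rangle,\qquad\langle c,w(N)\rangle=\langle\beta^*c\cup v_{2i}(N)^2,[N]\rangle.$$
By Theorem 6, the first number lies in $\mathbb Z_{(2)}$ and reduces to the second. ∎

Let $W$ be an oriented cohomology $(m+1)$-manifold with a proper map $(\beta,\tau):W\to B\times\mathbb R$. The level $K=\tau^{-1}(0)$ need not satisfy Poincaré duality or have finitely generated cohomology. The next two lemmas replace it by a Poincaré complex.

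Let $\mathcal L$ be the local system on $W$ induced from the universal cover of $B$. For an interval $J$, put $M_J=R\Gamma_c(\tau^{-1}J;\mathcal L)$. Set
$$M=M_{(-1,1)},\qquad S_-=M_{(-2,-1]},\qquad S_+=M_{[1,2)},$$
and let $d_\pm:S_\pm[-1]\to M$ be the connecting maps.

**Lemma 14.** *There are morphisms $R_\pm\to S_\pm$ in the derived category of $\Lambda$ such that the induced map $R_-[-1]\oplus R_+[-1]\to M$ has perfect cone.*

*Proof.* The following maps, given by restriction and extension by zero, are negligible:

(a) $M_{(x,y]}\to M_{(x',y']}$ for $x'<x<y'<y$;

(b) $M_{(x,y)}\to M_{(x',y')}$ for $x'<x<y<y'$.

Indeed, each is a restriction map of compact pairs to which Lemma 10 applies. For (a), take the preimages of $([a-1,y],[a-1,x])$ and $([a,y'],[a,x'])$, with $a<x'$. For (b), take two nested large intervals and the complements in them of $(x,y)$ and $(x',y')$.

We work in $\mathcal Q$. Write $r_y:M\to M_{(-1,y]}$ for restriction and $j:M_{(0,1)}\to M$ for extension by zero. By (a), the restriction $M_{(-1,1/2]}\to M_{(-1,0]}$ becomes zero in $M_{(-2,0]}$. It therefore equals $r_0d_-s$ for some $s:M_{(-1,1/2]}\to S_-[-1]$. Put
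$$e=d_-\,s\,r_{1/2}:M\to M.$$
Then $r_0e=r_0$, so $1-e$ factors through $j$.

The map $r_{1/2}j$ factors through $M_{(0,3/4]}\to M_{(-1,1/2]}$ and vanishes by (a). Hence $e(1-e)=0$. By (b), $j$ becomes zero in $M_{(-1,2)}$, so it factors through $d_+$. Thus $e$ is an idempotent that factors through $d_-$, while $1-e$ factors through $d_+$.

Idempotents split in $\mathcal Q$. Indeed, we may restrict to complexes of cardinality at most a fixed large cardinal. These admit countable sums, so their $K$-theory vanishes. The localization sequence [Sc] then identifies $K_0$ of the idempotent completion of $\mathcal Q$ with $K_{-1}(\Lambda)=0$. Dense triangulated subcategories correspond to subgroups of $K_0$ [T, Theorem 2.1], so $\mathcal Q$ equals its idempotent completion.

Consequently $M=M_-\oplus M_+$ in $\mathcal Q$, and the inclusion of $M_\pm$ factors through $d_\pm$. Represent the resulting morphisms $M_\pm[1]\to S_\pm$ by fractions $M_\pm[1]\leftarrow R_\pm\to S_\pm$. The map in the statement is then invertible in $\mathcal Q$, so its cone is perfect. ∎

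**Lemma 15.** *There is an $m$-dimensional Poincaré complex $C$ over $\Lambda$ with*
$$\operatorname{sign}(C;E)=\pm\operatorname{sig}(W),\qquad\langle c,v_0(C)\cdot v_0(C)\rangle\equiv\int_K\beta^*c\pmod2.$$

*Proof. Construction.* Let $I=[-1,1]$, $Z=\tau^{-1}[-2,2]$ and $Z^\circ=\tau^{-1}(-2,2)$. Let $f:Z\to I$ be $\tau$ followed by the nearest-point retraction. In the derived $\infty$-category of sheaves of $\Lambda$-modules on $I$, put
$$\mathcal F=Rf_*(\mathcal L|_Z),\qquad\mathcal F^\circ=Rf_*\mathcal L_{Z^\circ},$$
where $\mathcal L_{Z^\circ}$ is extended by zero. Let
$$\mathbb D=R\mathcal Hom_\Lambda(\,\cdot\,,\omega_I\otimes\Lambda)[-m-1]$$
be shifted Verdier duality.

Cup product and $\int_W$ give a symmetric structure on $\mathcal F^\circ$. Its adjoint factors as $\mathcal F^\circ\to\mathcal F\to\mathbb D\mathcal F^\circ$. Both arrows are isomorphisms over $(-1,1)$, the second by Theorem 1(5).

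The stalks of $\mathcal F^\circ$ at $\pm1$ are $S_\pm$. Regard $R_\pm$ and $S_\pm$ as sheaves supported at $\pm1$, and form the homotopy pullback
$$\mathcal A=\mathcal F^\circ\times_{S_-\oplus S_+}(R_-\oplus R_+).$$
The map $\mathcal A\to\mathcal F^\circ$ is an isomorphism over $(-1,1)$, and $D=R\Gamma(I;\mathcal A)$ is perfect by Lemma 14. Pull the symmetric structure back to $\mathcal A$, and put $\mathcal B=\mathbb D\mathcal A$. The adjoint factors as
$$\mathcal A\to\mathcal F\to\mathcal B,$$
and both arrows are isomorphisms over $(-1,1)$. Verdier duality gives $R\Gamma(I;\mathcal B)=D^\vee$.

The biduality map $\mathcal A\to\mathbb D\mathbb D\mathcal A$ is an isomorphism over $(-1,1)$, because the symmetric form is nonsingular there. It is an isomorphism on global sections, because $D$ is perfect. Its cone is supported at two points and has no cohomology, so it is zero.

We may therefore apply the boundary construction to $\mathcal A$, in the category of $\mathbb D$-reflexive complexes with perfect global sections. The cone of $\mathcal A\to\mathcal B$ is supported at $\pm1$; call its stalks $C_\pm$. Sheaves with disjoint closed supports have no pairing with each other. Taking global sections thus gives an orthogonal decomposition of Poincaré complexes
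$$\partial D=C_-\oplus C_+.$$
We take $C=C_+$.

*Comparison of products.* The stalk $\mathcal B_0$ is $R\Gamma(K;\mathcal L)$. A class $x\in H^*(D^\vee;V)$ therefore has images $x_0\in H^*(K;V)$ and $x_+\in H^*(C;V)$. We claim that
$$y_+\cdot x_+=\pm\,y_0\cdot x_0,\tag{$**$}$$
where the right side is defined by $\int_K$ and the sign depends only on degrees.

On $[0,1]$ there is an exact triangle
$$\mathcal A_{(0,1]}\to\mathcal B_{[0,1]}\to\mathcal B_0\oplus C_+.$$
Hence the two composites $D^\vee\to\mathcal B_0\xrightarrow{\delta_0}D[1]$ and $D^\vee\to C_+\xrightarrow{\delta}D[1]$ have sum zero. By orthogonality and Proposition 8, $y_+\cdot x_+$ is, up to sign, the evaluation of $y$ on $\delta x_+$, and therefore on $\delta_0x_0$.

The map $\delta_0$ factors through the coboundary $R\Gamma(K;\mathcal L)\to M_{(0,1)}[1]$. Over $(0,1)$, evaluation is cup product followed by $\int_W$. Since $y\cup\delta_0x_0=\pm\delta_0(y_0\cup x_0)$, we obtain $(**)$. These are identities between $\Lambda$-valued pairings of complexes, so they hold with all coefficients.

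*The signature.* The image of $H^k(D^\vee;E)$ in $H^k(C_-;E)\oplus H^k(C_+;E)$ equals its own orthogonal. Its projection to $H^k(C;E)$ therefore contains its own orthogonal, and so has signature $\operatorname{sign}(C;E)$. By $(**)$, this is, up to sign, the signature of the image $\Pi$ of $H^k(D^\vee;E)$ in $H^k(K;E)$.

The space $\Pi$ is finite-dimensional because $D^\vee$ is perfect. By Mayer–Vietoris, $\Pi=\Pi_-\cap\Pi_+$, where $\Pi_-$ and $\Pi_+$ are the images of $H^k([-1,0];\mathcal B\otimes_\Lambda E)$ and $H^k([0,1];\mathcal B\otimes_\Lambda E)$. The map $\mathcal F\to\mathcal B$ shows that $\Pi_\pm$ contains the image of $H^k(Z\cap W_\pm;E)$, and hence contains $P_\pm$. By Lemma 11, the signature of $\Pi$ is $\operatorname{sig}(W)$.

*The Wu class.* Let $y\in H^0(D^\vee;\mathbb Z/2)$ be the image of $1\in H^0(Z;\mathbb Z/2)$ under $\mathcal F\to\mathcal B$. For $x\in H^m(\partial D;\mathbb Z/2)$, let $x'$ be the image of $\delta x$ in $H^{m+1}_c(Z^\circ;\mathbb Z/2)$. Proposition 8 and $(*)$ give
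$$q_0(x)=q_0(\delta x)=\int_WSq^0x'=\int_Wx'=\rho y\cdot x.$$
Thus $v_0(\partial D)=\rho y$, and $v_0(C)=y_+$. Since $y_0=1$, formulas $(**)$ and $(*)$ give
$$\langle c,v_0(C)\cdot v_0(C)\rangle=\langle c,1\cdot1\rangle\equiv\int_K\beta^*c\pmod2.\qquad∎$$

## Proofs of the Theorems

**Proof of Theorem C(1).** Put $m=n+1$, and let $G$ be the acting group. For a space $Z$, write
$$h(Z)=[\Sigma^2Z^+,T]\otimes\mathbb Q=\bigoplus_ih^i(Z),\qquad h^i(Z)=H^i_c(Z;\mathbb Q)\otimes\pi_{i+2}(T).$$
Extend $g$ over $Y\times\mathbb R^2$ by the base point. This does not change its cut. By the hypothesis on $U$, its class $x$ lies in $h^n(Y)$.

For each closed subgroup $H\subset G$, Theorem 2 gives $h^n(Y/H)\cong h^n(Y)$. Let $x_H$ correspond to $x$. By Lemma 12, $\operatorname{sig}_H$ extends linearly to $h(Y/H)$. The function $s=\operatorname{sig}_G(x_G)$ is locally constant on $G$ and satisfies
$$s(1)=\operatorname{sig}(g),\qquad s|_H=\operatorname{sig}_H(x_H).$$
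The identity is not isolated in $G$. It therefore suffices to prove that $s(\gamma)=0$ for every $\gamma\ne1$.

Let $H$ be the closure of the group generated by $\gamma$, and choose $y\in Y$ with $\gamma y\ne y$. As $H$ is profinite and abelian, it has a character $\chi$ of finite order that is trivial on the stabilizer $H_y$ and has $\chi(\gamma)\ne1$.

The finite group $H/\ker\chi$ acts on $Y/\ker\chi$, with trivial stabilizer at the image of $y$. Choose an open neighborhood of that image whose translates are disjoint. The preimage of their union is an $H$-invariant open set $O\subset Y$. It carries a locally constant function $u:O\to S^1$ with
$$u(\eta z)=\chi(\eta)u(z)\qquad(\eta\in H,\ z\in O).$$

The map $H^n_c(O;\mathbb Q)\to H^n_c(Y;\mathbb Q)$ is onto. By averaging and Theorem 2, so is $h^n(O/H)\to h^n(Y/H)$. A positive multiple of $x_H$ is therefore represented by an $H$-invariant map whose cut $W$ lies in $O\times\mathbb R^2$.

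Multiplication by $u$ is an isometry of $H^k(W;E)$ that twists the action of $H$ by $\chi$. Hence $\chi\cdot\operatorname{sig}_H(W)=\operatorname{sig}_H(W)$. Evaluating at $\gamma$ gives $s(\gamma)=0$. ∎

For a topological manifold we may take $U\cong\mathbb R^n$. Then the identity map to $T=S^{m+1}\supset B_0\times\mathbb R$ has nonzero signature by Theorem 5. In general we proceed as follows.

**Proof of Theorem C(2).** Again put $m=n+1$. By continuity, a generator of $H^n_c(U;\mathbb Z)$ is induced from a class $u\in H^n(P;\mathbb Z)$ by a pointed map of $U^+$ to a finite complex $P$. Let $Q$ be a compact smooth manifold with boundary that is homotopy equivalent to $\Sigma P$. Let $v\in H^m(Q;\mathbb Z)$ correspond to the suspension of $u$.

Write $S$ for unreduced suspension, based at the south pole, and $\sigma$ for suspension in cohomology. We have a pointed map
$$g_1:(U\times\mathbb R^2)^+\to SQ$$
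such that $g_1^*\sigma v$ is a generator. By Theorem 3(2), there is a smooth map $\phi:Q\to S^m$ that pulls the fundamental class back to a nonzero multiple of $v$.

Embed $B_0\times\mathbb R$ as an open subset of $\mathbb R^{m+1}\setminus\{0\}=S^m\times\mathbb R$, with the origin on the bounded side of the hypersurfaces $B_0\times t$. These hypersurfaces separate the two ends of $S^m\times\mathbb R$, and project to $S^m$ with degree $\pm1$. By Sard's theorem, one of them is transverse to $\phi\times\mathrm{id}$ and to its restriction to $\partial Q\times\mathbb R$. Its preimage $B_1$ is a compact manifold with boundary. It has a collar $B_1\times\mathbb R$ and separates the ends of $Q\times\mathbb R$.

Let $c_1\in H^m(B_1;\mathbb Z)$ be the pullback of $v$, and let $E_1$ be the pullback of $E_0$. The square
$$\begin{array}{ccc}B_1&\longrightarrow&B_0\\\downarrow&&\downarrow\\Q&\xrightarrow{\ \phi\ }&S^m\end{array}$$
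commutes. Hence $\kappa(E_1)=\lambda c_1$ for some rational $\lambda\ne0$.

Collapsing the two sides of the collar to the poles gives $g_2:SQ\to SB_1$. The closed covers of $Q\times\mathbb R$ determined by $B_1$ and by $Q\times0$ agree outside a compact set. They therefore have the same class $\theta\in H^1_c(Q\times\mathbb R)$. Both $g_2^*\sigma c_1$ and $\sigma v$ are the image of $\theta\cup v$, so they are equal.

Attach arcs to $B_1$ to obtain a connected complex $B_1'$, and extend $c_1$ and the map to $B_0$ over the arcs. Take $B\to B_1'$ as in Theorem 7, and let $c$ and $E$ be the pullbacks to $B$. We still have $\kappa(E)=\lambda c$. The map $SB\to SB_1'$ is a homology isomorphism of simply connected complexes, so it has a pointed homotopy inverse. Composing $g_2g_1$ with this inverse gives
$$g:(U\times\mathbb R^2)^+\to T=SB$$
such that $g^*\sigma c$ is a generator.

For the cut of $g$, this says that $\int_K\beta^*c=\pm1$. By Lemmas 13 and 15, $\lambda^{-1}\operatorname{sig}(g)$ is a unit of $\mathbb Z_{(2)}$. In particular it is not zero. ∎

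**Proof of Theorem A.** If the group is not a Lie group, Theorem 4 gives an infinite profinite group $G$ acting effectively on a connected cohomology manifold $Y$.

We may assume that $Y$ is oriented and that $G$ preserves the orientation. If $Y$ is orientable, pass to an open subgroup of index at most two. Otherwise use the canonical lift of the action to the connected orientation cover. This lift is continuous: each point lies in an orientable open set invariant under an open subgroup, and the top compactly supported classes of that set have open stabilizers by Theorem 2.

After multiplying $Y$ by a Euclidean space with trivial action, its dimension is $3$ modulo $4$. Choose $U$ by Theorem 1(3). The two parts of Theorem C now contradict each other. ∎

**Corollary A.** *The following are Lie groups in the compact-open topology:*

1. *the isometry group of a connected cohomology manifold with any compatible metric, and in particular of a finite-dimensional Busemann $G$-space;*
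2. *the group of continuous automorphisms of a finite-dimensional compact connected projective plane, or more generally of such a generalized $n$-gon with $n\ge3$.*

*Proof.* The isometry group of a connected locally compact metric space is locally compact [vDW]. Finite-dimensional Busemann $G$-spaces are ENR homology manifolds by a theorem of P. Thurston; see [BHR, §3]. In (2), the group is locally compact [BS]. It acts effectively on the point space, which is a connected ENR homology manifold [K, Ch. 3]. ENR homology manifolds are cohomology manifolds, so Theorem A applies. ∎

## Actions That Raise Dimension by Three

In this section $G=A_p$, written additively, and $n\ge3$. Simplicial complexes have compatibly ordered simplices, actions preserve the orderings, and products carry the resulting triangulations. For a finite complex $S$, let
$$Z(S)=\bigcup_jS^{G/p^jG}$$
be the complex of locally constant maps $G\to S$. The group $G$ acts on it by translation, with open stabilizers.

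**Lemma 16.** *Let $S$ be the $n$-skeleton of a simplex, and let $H\subset G$ be an open subgroup. Then $\tilde H_i(Z(S)/H;\mathbb Z/p^\infty)=0$ for $i\le n+2$.*

*Proof.* Let $C$ be the reduced integral chain complex of $Z(S)$. The complex of coinvariants $C_H$ computes the reduced homology of the orbit space.

The complex $S$ is homotopy equivalent to a possibly empty wedge of $n$-spheres. Hence $H_i(C)=0$ for $i<2n$, $i\ne n$. The module $M=H_n(C)$ consists of the locally constant functions $G\to H_n(S)$. Its coinvariants $M_H$ are a sum of copies of
$$\varinjlim(\mathbb Z\xrightarrow{p}\mathbb Z\xrightarrow{p}\cdots)=\mathbb Z[1/p].$$

Each fixed set in $S^{G/p^jG}$ is a power of $S$, and so is $(n-1)$-connected. Therefore $S^{G/p^jG}$ is equivariantly homotopy equivalent to an equivariant CW complex whose $(n-1)$-skeleton is a point. Passing to the limit, we get $H_i(C^H)=0$ for $i<n$. The image of $H_n(C^H)\to M$ is exactly $M^H$, since every invariant class comes from the fixed set $S^{G/H}$.

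Let $t$ be a topological generator of $H$, and put $N=(t-1)C\cong C/C^H$. The preceding paragraph gives $H_i(N)=0$ for $i<n$ and $H_n(N)=M/M^H$. The map $H_n(N)\to M$ is induced by $t-1$, so it is injective. The sequence $0\to N\to C\to C_H\to0$ now gives
$$H_i(C_H)=0\ \ (i<n),\qquad H_n(C_H)=M_H,\qquad H_{n+1}(C_H)=0.$$
Since $n+2<2n$, we also have $H_{n+2}(C_H)\otimes\mathbb Q=H_{n+2}(C;\mathbb Q)_H=0$. So $H_{n+2}(C_H)$ is a torsion group.

Tensoring with $\mathbb Z/p^\infty$ kills both $\mathbb Z[1/p]$ and all torsion groups. The homology of $C_H$ is torsion-free through degree $n+1$. The universal coefficient theorem completes the proof. ∎

**Proof of Theorem B.** Let $K$ be a finite complex on which $G$ acts through a finite quotient, and let $K'$ be its barycentric subdivision. Let $G$ act on $Z(K^{(n)})$ by $(g\phi)(a)=g\,\phi(a-g)$. Define the invariant subcomplex
$$\hat K=\bigcup_{\sigma_0<\dots<\sigma_r}[\hat\sigma_0,\dots,\hat\sigma_r]\times Z(\sigma_0^{(n)})\ \subset\ K'\times Z(K^{(n)}),$$
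where $\hat\sigma$ is the barycenter of $\sigma$. It has an equivariant projection $f:\hat K\to K$. It also has a map $e:\hat K\to K^{(n)}$, given by $e(x,\phi)=\phi(0)$, which need not be equivariant. For every $z\in\hat K$, the points $f(z)$ and $e(z)$ lie in a common simplex of $K$.

Filter $\hat K/G$ by the preimages of the skeleta of $K'/G$. The part over an open cell is the product of that cell with $Z(\sigma_0^{(n)})/H$, where $H$ is the stabilizer of the corresponding simplex of $K'$. This subgroup is open and fixes $\sigma_0$ pointwise, so Lemma 16 applies. In the homology spectral sequence with coefficients $\mathbb Z/p^\infty$, rows $1$ through $n+2$ vanish, and row $0$ is the chain complex of $K'/G$. Hence
$$H_{n+3}(\hat K/G;\mathbb Z/p^\infty)\to H_{n+3}(K/G;\mathbb Z/p^\infty)$$
is onto.

Start with $K_1=S^{n+3}$, the trivial action, and a nonzero class $z_1\in H_{n+3}(K_1;\mathbb Z/p^\infty)$. Suppose that $K_1\leftarrow\dots\leftarrow K_i$ and $z_i\in H_{n+3}(K_i/G;\mathbb Z/p^\infty)$ have been constructed, with a fixed metric on each $K_j$. Subdivide $K_i$ barycentrically until the images of its simplices in all $K_j$, $j\le i$, have diameter less than $1/i$. Lift $z_i$ to a class on $\hat K_i/G$. A cycle representing the lift is carried by $K_{i+1}/G$, for some finite invariant subcomplex $K_{i+1}\subset\hat K_i$ of dimension $n+3$. Let $z_{i+1}$ be its class there.

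Let $X=\varprojlim K_i$. This is a compact metric $G$-space, and $X/G=\varprojlim K_i/G$ has dimension at most $n+3$. The pullback of a generator of $H^{n+3}(K_1;\mathbb Z)$ to $K_i/G$ evaluates nontrivially on $z_i$, for every $i$. By continuity, $H^{n+3}(X/G;\mathbb Z)\ne0$. Therefore
$$\dim X/G=\dim_{\mathbb Z}X/G=n+3.$$

If two points have the same image under $X\to K_{i+1}\xrightarrow{e}K_i^{(n)}$, then their coordinates in $K_i$ lie in intersecting simplices. Their first $i$ coordinates are thus within $2/i$ of each other. So $X$ admits maps with arbitrarily small fibers to polyhedra of dimension at most $n$, and $\dim X\le n$.

The action is effective, since every proper quotient of $A_p$ by a closed subgroup is finite, and finite groups do not raise dimension. Yang's inequality then gives $\dim X\ge n$. ∎
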